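# Convergence of isoparametric BGN methods of every degree for mean curvature flow and surface diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isoparametric finite element methods of Garcke, Nürnberg, Praetorius and Zhang converge for mean curvature flow and surface diffusion of closed curves and surfaces. The result covers every degree $\ell\ge1$, numerical integration, and the nonlinear volume-preserving scheme. In particular, it covers the original piecewise linear, mass-lumped method of Barrett, Garcke and Nürnberg (BGN) on unstructured triangulations. For $h^{2-\varepsilon}\le\tau\le h^\varepsilon$, the discrete solutions exist, the meshes stay regular, and the Hausdorff error is $O(\tau)$. For $\tau\le h$, the spatial part of the error has the optimal order $\ell+1$. For $\ell\ge5$ we also treat time steps $\tau\ll h^2$.

## 1. Introduction

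Parametric finite element methods for curvature flows go back to Dziuk [11]. The variant of Barrett, Garcke and Nürnberg [6, 7, 8] is unconditionally stable and moves the vertices tangentially in a way that usually keeps the mesh regular. Bao and Zhao [5] modified it so that it conserves volume under surface diffusion. Garcke, Nürnberg, Praetorius and Zhang [14] extended these schemes to isoparametric elements of any degree. Their stability and structure-preservation theorems assume that the discrete surfaces are nondegenerate and, for the nonlinear scheme, that a solution exists. They observed convergence numerically. Related structure-preserving schemes of high order in time have since appeared [4, 20, 23].

Error estimates are known for several other parametric methods [2, 15, 16, 17] and for a stabilized BGN method for curves [3]. The unmodified BGN method has been analyzed only recently, and only for mean curvature flow. Li [18] proved second-order convergence for curves with $\tau=h^2$; see also Rao [21]. For surfaces, Li [19] proved an $O(h^2)$ bound for the volume of the symmetric difference. That result requires $\ell\ge6$, exact integration, $c_0h^2\le\tau\le C_0h^2$, and the existence of two auxiliary flows. We know of no convergence result for the BGN method on surfaces with $\ell\le5$, and of none for the BGN or Bao–Zhao schemes for surface diffusion.

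Our main aim is to close these gaps. For both flows and all $\ell\ge1$, we show that the schemes of [14] are solvable, stay nondegenerate, and satisfy

$$
d_{\mathrm H}\big(\Gamma_h^m,\Gamma(t_m)\big)\le C\tau\qquad\text{if } h^{2-\varepsilon}\le\tau\le h^\varepsilon ,
$$

where $d_{\mathrm H}$ is the Hausdorff distance. For linear elements this gives every order below two.

The obstacle for low degrees is that $H^1$ estimates and inverse inequalities do not control the mesh. We work in $W^{1,p}$ with large $p$ instead. Let $\rho$ be the height of $\Gamma_h^m$ over a smooth comparison surface, and let $R\rho$ be its Ritz projection. The main step is the estimate

$$
\|Z\|_{W^{1,p}}\le C\big(h^\ell(h+\tau)+\|R\rho\|_{W^{1,p}}\big)
$$

for the deviation $Z$ of one discrete displacement from the smooth one. The accumulated tangential error does not appear on the right. Moreover, $R\rho$ solves a parabolic equation with a small right-hand side, and it is superconvergent after an initial layer. Hence the deviations can be summed over all $T/\tau$ steps.

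Our second aim is to reach smaller time steps. For $\ell\ge5$ we allow $\tau\ge h^\alpha$ with any $\alpha<\min\{2(\ell-1)/3,\,6\}$. For smooth solutions this contains the range of [19] and gives orders higher than two.

Several ideas come from earlier work. Comparison with a smooth flow obtained by expansion in $\tau$ was introduced for the BGN method by Li [18, 19]. We construct such a flow to any order, by solving linear problems only. Measuring the error by projection at each step is due to Bai and Li [2]. The limiting tangential velocity of the linear schemes was identified by Hu and Li [15]. The use of $h^2\ll\tau$ in a duality argument is familiar from parabolic problems on changing meshes [12].

Section 2 recalls the schemes and states the results. Section 3 collects auxiliary estimates. Sections 4 and 5 contain the two convergence proofs, and Section 6 says what remains open. The comparison surfaces are constructed in Appendix A.

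## 2. Isoparametric finite element approximation

### 2.1. The schemes

Let $d\in\{2,3\}$. The word "surface" includes curves. Let $\Gamma(t)\subset\mathbb R^d$, $0\le t\le T$, be a $C^\infty$ family of closed, connected, embedded surfaces with outer normal $n$ and normal velocity

$$
\mathcal V=(-\Delta_\Gamma)^sH,\qquad Hn=\Delta_\Gamma\mathrm{id}.
$$

The case $s=0$ is mean curvature flow, and $s=1$ is surface diffusion. We make two assumptions on the discretization.

- **$(\mathcal A1)$** The reference grids $\widehat\Gamma_h$ consist of flat simplices of diameter at most $h$ with vertices on $\Gamma(0)$. They are shape regular and quasi-uniform. The closest point projection $\pi_0$ maps $\widehat\Gamma_h$ homeomorphically onto $\Gamma(0)$.
- **$(\mathcal A2)$** The symbol $\int^h$ denotes exact integration, or an elementwise quadrature rule that has positive weights and is exact to degree $2\ell-1$. If $s=0$, no nonzero polynomial of degree $\le\ell$ vanishes at all quadrature points.

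Let $\mathbb V$ be the space of continuous piecewise polynomials of degree $\le\ell$ on $\widehat\Gamma_h$, and let $I$ be Lagrange interpolation. Maps defined on $\Gamma(0)$ are transferred to $\widehat\Gamma_h$ by $\pi_0$.

For $Y:\widehat\Gamma_h\to\mathbb R^d$, put $\mathcal J(Y)=(\partial_1Y)^\perp$ if $d=2$ and $\mathcal J(Y)=\partial_1Y\times\partial_2Y$ if $d=3$. Derivatives are taken in an oriented orthonormal frame of each element. With $\nabla_Y$ the surface gradient induced by $Y$, define

$$
m_Y^h(u,w)=\int^h_{\widehat\Gamma_h}uw\,|\mathcal J(Y)|,\qquad a_Y^h(u,w)=\int^h_{\widehat\Gamma_h}\nabla_Yu\cdot\nabla_Yw\,|\mathcal J(Y)|.
$$

Set $c_Y^h=m_Y^h$ if $s=0$ and $c_Y^h=a_Y^h$ if $s=1$. We drop the superscript $h$ for exact integration. For $\vartheta\in\{0,1\}$, let

$$
\mathcal J^\vartheta(Y,Y')=\int_0^1\mathcal J\big(Y+\vartheta r(Y'-Y)\big)\,dr .
$$

**Isoparametric finite element method [14].** Let $Y^0=I\pi_0$ and $t_m=m\tau$. Given $Y^m$, find $(Y^{m+1},H_h^{m+1})\in\mathbb V^d\times\mathbb V$ such that, for all $(\varphi,\eta)\in\mathbb V\times\mathbb V^d$,

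$$
\begin{aligned}
\int^h_{\widehat\Gamma_h}\varphi\,(Y^{m+1}-Y^m)\cdot\mathcal J^\vartheta(Y^m,Y^{m+1})&=\tau\,c^h_{Y^m}(H_h^{m+1},\varphi),\\
\int^h_{\widehat\Gamma_h}H_h^{m+1}\eta\cdot\mathcal J^\vartheta(Y^m,Y^{m+1})+a^h_{Y^m}(Y^{m+1},\eta)&=0 .
\end{aligned}\tag{2.1}
$$

Set $\Gamma_h^m=Y^m(\widehat\Gamma_h)$.

The choices $(s,\vartheta)=(0,0)$ and $(1,0)$ give the linear schemes of [14], and $(1,1)$ gives the structure-preserving scheme. We consider these three cases. For $\ell=1$ and the vertex quadrature rule, they are the methods of [6, 7, 8] and [5].

### 2.2. Main results

Below, $X(t):\Gamma(0)\to\Gamma(t)$ is the smooth parametrization given by Lemma 3.2. Constants may depend on the exact solution, on the fixed parameters in the statements, and on $(\mathcal A1)$, $(\mathcal A2)$. They do not depend on $h$, $\tau$ or $m$.

**Theorem 2.1 (Convergence for every degree).** *Assume $(\mathcal A1)$ and $(\mathcal A2)$. Let $\ell\ge1$, $0<\varepsilon\le1$ and $1\le p<\infty$. If $h$ is sufficiently small and $h^{2-\varepsilon}\le\tau\le h^\varepsilon$, then (2.1) has a solution for all $t_m\le T$, which is unique if $\vartheta=0$. This solution has the following properties.*

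1. *Each $Y^m$ is a bi-Lipschitz embedding, and $\|Y^m-X(t_m)\|_{W^{1,\infty}(\widehat\Gamma_h)}\le Ch^{\varepsilon/2}$.*
2. *$d_{\mathrm H}(\Gamma_h^m,\Gamma(t_m))\le C\tau$.*
3. *There are smooth surfaces $\Sigma^m$, depending on $\tau$ but not on the grid, with $d_{\mathrm H}(\Sigma^m,\Gamma(t_m))\le C\tau$ and*
$$
\|\operatorname{dist}(\cdot,\Sigma^m)\|_{L^p(\Gamma_h^m)}\le Ch^\ell(h+\tau).
$$

**Remark 2.1.** Theorem 2.1 verifies the existence and nondegeneracy hypotheses in the stability theorems of [14]. Hence the discrete surface area of these solutions decreases. If $\vartheta=1$ and the quadrature is exact to degree $d(\ell-1)+1$, the enclosed volume is also conserved.

**Theorem 2.2 (Smaller time steps).** *Assume $(\mathcal A1)$, exact integration and $\vartheta=0$. Let $\ell\ge5$ and $2<\alpha<\min\{2(\ell-1)/3,\,6\}$. If $h$ is sufficiently small and $h^\alpha\le\tau\le h^{3/2}$, then (2.1) has a unique solution for all $t_m\le T$, and*

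$$
d_{\mathrm H}(\Gamma_h^m,\Gamma(t_m))+\|Y^m-X(t_m)\|_{W^{1,\infty}(\widehat\Gamma_h)}\le C\tau .
$$

## 3. Preliminaries

We write $x\lesssim y$ for $x\le Cy$.

### 3.1. Smooth comparison surfaces

On a smooth closed connected surface $\Sigma$, let $\nabla$ and $\Delta$ be the surface operators. Put $W=\nabla n$, $\Pi=\mathrm{Id}-n\otimes n$ and $H_\Sigma=-\operatorname{tr}W$. Let $(\cdot,\cdot)$ be the $L^2(\Sigma)$ product and $a(u,w)=(\nabla u,\nabla w)$. Set $c=(\cdot,\cdot)$ if $s=0$ and $c=a$ if $s=1$. We denote the $W^{j,r}(\Sigma)$ norm by $\|\cdot\|_{j,r}$ and the exponent conjugate to $r$ by $r'$.

With $(\nabla Z)^\top n=\sum_in_i\nabla Z_i$, define

$$
\beta(Z,\eta)=\frac\vartheta2\int_\Sigma H_\Sigma\,\eta\cdot\big(n\operatorname{div}Z-(\nabla Z)^\top n\big).
$$

We have $a(un,\eta)-a(u,n\cdot\eta)=\int_\Sigma(uW:\nabla\eta-\nabla u\cdot W\eta)$. Integration by parts therefore gives

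$$
\begin{aligned}
|a(un,\eta)-a(u,n\cdot\eta)|&\lesssim\min\{\|u\|_{0,r}\|\eta\|_{1,r'},\ \|u\|_{1,r}\|\eta\|_{0,r'}\},\\
|\beta(Z,\eta)|&\lesssim\|Z\|_{0,r}\|\eta\|_{1,r'} .
\end{aligned}\tag{3.1}
$$

**Lemma 3.1.** *Every tangential field $\xi$ satisfies $\|\xi\|_{1,2}^2\lesssim a(\xi,\xi)+\beta(\xi,\xi)$.*

*Proof.* Let $D\xi$ be the covariant derivative. Since $(\nabla\xi)^\top n=-W\xi$, we have $|\nabla\xi|^2=|D\xi|^2+|W\xi|^2$. By the Gauss equation,

$$
\beta(\xi,\xi)=-\frac\vartheta2\int_\Sigma(\operatorname{tr}W)\,\xi\cdot W\xi=-\frac\vartheta2\int_\Sigma\big(|W\xi|^2+\operatorname{Ric}(\xi,\xi)\big).
$$

The Ricci term vanishes for curves. For surfaces,

$$
\int_\Sigma\operatorname{Ric}(\xi,\xi)=\int_\Sigma\big((\operatorname{div}\xi)^2-\operatorname{tr}(D\xi\,D\xi)\big)=2\int_\Sigma\det D\xi\le\int_\Sigma|D\xi|^2 .
$$

Thus $a(\xi,\xi)+\beta(\xi,\xi)\ge\frac12a(\xi,\xi)$. The mean value $\bar\xi$ satisfies $\bar\xi\cdot n=(\bar\xi-\xi)\cdot n$, and $\int_\Sigma n\otimes n$ is positive definite. Poincaré's inequality completes the proof. ∎

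**Lemma 3.2.** *There is a smooth family of diffeomorphisms $X(t):\Gamma(0)\to\Gamma(t)$ with $X(0)=\mathrm{id}$ and the following property. For every $N$ and all small $\tau$, there are embeddings $X^m=X(t_m)+O(\tau)$ of $\Gamma(0)$ with $X^0=\mathrm{id}$. On $\Sigma^m=X^m(\Gamma(0))$, define $v$ and $\nu$ by*

$$
X^{m+1}=(\mathrm{id}+\tau v)\circ X^m,\qquad \nu\circ X^m=\mathcal J^\vartheta(X^m,X^{m+1})/|\mathcal J(X^m)| .
$$

*Then $v=O(1)$ and $\nu=n+O(\vartheta\tau)$, and there is a function $H=H_{\Sigma^m}+O(\tau)$ with*

$$
v\cdot\nu=(-\Delta)^sH+O(\tau^N),\qquad H\nu=\Delta(\mathrm{id}+\tau v)+O(\tau^N).\tag{3.2}
$$

*All bounds hold in every $C^j$ norm.*

The proof is in Appendix A. The $\Sigma^m$ lie in a compact family of smooth surfaces, so the constants below are uniform in $m$ and $\tau$.

Put $k=2+2s$ and $A=(-\Delta)^{1+s}$. For $1<r<\infty$, $0\le b-b'\le k$ and $\tau\le j\tau\le T$,

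$$
\|(1+\tau A)^{-j}f\|_{b,r}\lesssim(j\tau)^{-(b-b')/k}\|f\|_{b',r}.\tag{3.3}
$$

This is the usual parabolic smoothing estimate. It follows from the multiplier theorem of [22]: the operator $\Phi((1-\Delta)^{1/2})$ is bounded on $L^r(\Sigma)$ if $x^i\Phi^{(i)}(x)$ is bounded on $[1,\infty)$ for $i\le d$.

### 3.2. Finite element estimates

Let $[\![f]\!]_j$ be the largest $C^j$ norm of $f$ on an element of $\widehat\Gamma_h$. We call $f$ *piecewise smooth* if $[\![f]\!]_j\lesssim1$ for every $j$.

Let $\Sigma=\Sigma^m$, and let $P:\widehat\Gamma_h\to\Sigma$ be a piecewise smooth, uniformly bi-Lipschitz homeomorphism. We identify functions on $\widehat\Gamma_h$ and on $\Sigma$ through $P$, and write $\int^h_\Sigma f=\int^h_{\widehat\Gamma_h}f\,|\mathcal J(P)|$. In this subsection, $\varphi,\chi\in\mathbb V$ and $1<r<\infty$.

We use the standard interpolation and inverse estimates, including $[\![\varphi]\!]_j\lesssim h^{1-\ell}\|\varphi\|_{1,\infty}$ for all $j$. For smooth $f$ we also have superapproximation:

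$$
\|(1-I)(f\varphi)\|_{0,r}+h\|(1-I)(f\varphi)\|_{1,r}\lesssim h^2\|\varphi\|_{1,r}.\tag{3.4}
$$

*Ritz projection.* Define $Ru\in\mathbb V$ by $(u-Ru,1)=0$ and $a(u-Ru,\chi)=0$ for all $\chi$. Then

$$
\|\nabla\varphi\|_{0,r}\lesssim\sup_\chi\frac{a(\varphi,\chi)}{\|\chi\|_{1,r'}},\qquad
\|u-Ru\|_{0,r}+h\|u-Ru\|_{1,r}\lesssim h\inf_\chi\|u-\chi\|_{1,r}.\tag{3.5}
$$

To see this, first let $P$ be the closest point lift of a shape-regular, quasi-uniform flat triangulation with vertices on $\Sigma$. Then $R$ is stable in $W^{1,\infty}$ by [10, Theorem 3.2]; see also [1]. For curves this is elementary. Interpolation and duality give stability in $W^{1,r}$, and hence the first inequality.

A general $P$ differs by $O(h)$ in $W^{1,\infty}$ from the lift of its piecewise affine interpolant. This changes the coefficients of $a$ by $O(h)$, so the first inequality persists. The second follows from it by the Aubin–Nitsche argument.

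*Quadrature.* Let $\mathcal Q=\int_\Sigma^h-\int_\Sigma$, and let $\partial\varphi$ stand for $\varphi$ or one of its first derivatives. For piecewise smooth $f$,

$$
|\mathcal Q(f\,\partial\chi)|\lesssim h^{\ell+1}\|\chi\|_{1,r'},\qquad
|\mathcal Q(f\,\partial\varphi\,\partial\chi)|\lesssim h^2\|\varphi\|_{1,r}\|\chi\|_{1,r'}.\tag{3.6}
$$

Indeed, on each element, split an undifferentiated function into its mean and a remainder. The remainder has degree $\ell$ and is bounded by $h$ times the gradient, while derivatives have degree $\ell-1$. Now expand $f$ until the total degree is $2\ell-1$.

*Mass matrix.* Let $s=0$ and $|\mathcal J(Y)|\simeq1$. By $(\mathcal A2)$, the matrix of $m^h_Y$ is sparse, positive definite and uniformly well conditioned. The entries of its inverse therefore decay exponentially in the graph distance [9]. Hence

$$
\|\varphi\|_{0,r}\lesssim\sup_\chi m_Y^h(\varphi,\chi)/\|\chi\|_{0,r'} .\tag{3.7}
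$$

*The weighted normal.* The derivative $\mathcal J'(U)Z$ is an exact form. It equals $(dZ)^\perp$ for curves and $d(Z\times dU)$ for surfaces. By Stokes' theorem, for Lipschitz $U$ and $Z$,

$$
\Big|\int_{\widehat\Gamma_h}f\cdot\mathcal J'(U)Z\Big|\lesssim(1+\|U\|_{1,\infty})\|Z\|_{0,r}\|f\|_{1,r'} .\tag{3.8}
$$

For $\mathcal J'(U)-\mathcal J'(U')$, the first factor becomes $\|U-U'\|_{1,\infty}$.

Both bounds also hold for $\int^h$ if $U,U',Z\in\mathbb V^d$ and $f$ is a product of two finite element functions. In that case $\mathcal J'(U)Z$ has degree at most $2\ell-2$. The quadrature error is therefore controlled by $h\|\nabla f\|_{0,r'}\|\nabla Z\|_{0,r}$, and an inverse inequality applies.

Finally, for $p\ge4$, the Sobolev embeddings give

$$
\|fg\|_{j,p'}\lesssim\|f\|_{j,p}\|g\|_{1,p'},\qquad j=0,1.\tag{3.9}
$$

## 4. Convergence for elements of every degree

This section proves Theorem 2.1. Set $\kappa=\varepsilon/10$. We may assume $p\ge2/\kappa$, so that passing from $L^p$ to $L^\infty$ in $\mathbb V$ costs at most $h^{-\kappa}$. Take $N\ge(\ell+1)/\varepsilon$ in Lemma 3.2. Define

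$$
\gamma=h^\ell(h+\tau),\qquad\delta=\frac{h+\tau}{\tau^{1/2}},\qquad\lambda=h^{1-2\kappa}\frac{h+\tau}{\tau},\qquad\omega=h^{-3\kappa}(h+\tau).
$$

The restrictions on $\tau$ give

$$
\delta\lesssim h^{5\kappa},\qquad \omega\lesssim h^{7\kappa},\qquad \frac{h^2}\tau+h^{1-2\kappa}\le\lambda\lesssim\min\{\delta,h^{8\kappa}\}.
$$

Note also that $\delta h^\ell=\gamma\tau^{-1/2}$ and $\lambda\tau=h^{1-\ell-2\kappa}\gamma$.

We abbreviate $\|\cdot\|_j=\|\cdot\|_{j,p}$ and $\|\cdot\|'_j=\|\cdot\|_{j,p'}$. In an identity with a test function $\varphi$, the symbol $O(x)$ denotes a linear functional bounded by $Cx\|\varphi\|_1'$.

### 4.1. Error equations

We argue by induction on $m$. The first hypothesis is

$$
[\![Y^m-X^m]\!]_\ell\le h^\kappa.\tag{H1}
$$

Since $Y^m$ has degree $\ell$, it is then piecewise smooth. Let $P^m$ be its closest point projection onto $\Sigma^m$, and let $\rho^m$ be its signed distance from $\Sigma^m$. Both are piecewise smooth. The map $P^m$ is close to $X^m$ in $W^{1,\infty}$, so it is a bi-Lipschitz homeomorphism.

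We apply Section 3.2 with $P=P^m$, and omit $m$ where possible. Thus $Y=\mathrm{id}+\rho n$ on $\Sigma$. Put

$$
\theta=R\rho,\qquad w=\rho-\theta .
$$

By (3.5), $\|w\|_{0,r}+h\|w\|_{1,r}\lesssim h^{\ell+1}$ for every $1<r<\infty$. The second hypothesis is

$$
\|\theta^m\|_0\le h^{-\kappa}\gamma,\qquad\text{and}\qquad\|\theta^m\|_1\le h^{-\kappa}\gamma\,t_m^{-1/2}\ \text{ if } m\ge1.\tag{H2}
$$

Both hypotheses hold for $m=0$. Indeed, $\rho^0$ vanishes at the nodes, so $\|\theta^0\|_{0,r}+h\|\theta^0\|_{1,r}\lesssim h^{\ell+1}$.

Assume that they hold up to index $m$, and that $t_{m+1}\le T$. Define

$$
E_m=\gamma+\|\theta^m\|_0,\qquad\Theta_m=\gamma+\|\theta^m\|_1,\qquad g_m=\gamma\,t_{m+1}^{-1/2}.
$$

For $m\ge1$ we have $\|\theta\|_{1,\infty}\lesssim h^{-2\kappa}\delta h^\ell\lesssim h^\ell$. Hence, for all $m\ge0$,

$$
\begin{gathered}
\|\rho\|_0\lesssim E\lesssim h^{-\kappa}\gamma,\qquad \|\rho\|_{1,2p}+\Theta\lesssim h^\ell,\qquad \delta\Theta\lesssim g,\\
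\|\rho\|_{0,\infty}\lesssim h^{-2\kappa}\gamma,\qquad\|\rho\|_{1,\infty}\lesssim h^{\ell-\kappa}.
\end{gathered}\tag{4.1}
$$

The last two bounds follow by applying inverse estimates to $I\rho$.

We write the unknowns as

$$
Y^{m+1}=Y+\tau Iv+Z,\qquad H_h^{m+1}=RH+K .
$$

The function $RH$ is piecewise smooth, because $[\![RH-IH]\!]_j\lesssim h^{1-\kappa}$. Set

$$
\nu_h(Z)=\frac{\mathcal J^\vartheta(Y,Y+\tau Iv+Z)}{|\mathcal J(P)|},\qquad
\mathcal D_{\bar Z}Z=\frac\vartheta2\,\frac{\mathcal J'\big(Y+\frac23\tau Iv+\frac13\bar Z\big)Z}{|\mathcal J(P)|}.
$$

Since $\mathcal J$ is at most quadratic, $\nu_h(Z)=\nu_h(0)+\mathcal D_ZZ$.

Let $\bar Z\in\mathbb V^d$ satisfy $\|\bar Z\|_0\le h^{-2\kappa}\gamma$. Then $\|\bar Z\|_0\le\lambda\tau$ and $\|\bar Z\|_{1,\infty}\lesssim\omega$. Consider the following linear problem for $(Z,K)$:

$$
\begin{aligned}
\frac1\tau\int^h_\Sigma\varphi Z\cdot\nu_h(\bar Z)+\int^h_\Sigma\varphi\,Iv\cdot\mathcal D_{\bar Z}Z-c_Y^h(K,\varphi)&=r_1(\varphi),\\
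\int^h_\Sigma K\eta\cdot\nu_h(\bar Z)+\int^h_\Sigma RH\,\eta\cdot\mathcal D_{\bar Z}Z+a_Y^h(Z,\eta)+a(\theta,n\cdot\eta)&=r_2(\eta),
\end{aligned}\tag{4.2}
$$

where

$$
\begin{aligned}
r_1(\varphi)&=c_Y^h(RH,\varphi)-\int^h_\Sigma\varphi\,Iv\cdot\nu_h(0),\\
r_2(\eta)&=a(\theta,n\cdot\eta)-\int^h_\Sigma RH\,\eta\cdot\nu_h(0)-a_Y^h(Y+\tau Iv,\eta).
\end{aligned}
$$

For $\bar Z=Z$, this is the scheme (2.1). For $\vartheta=0$, it does not involve $\bar Z$.

Let $\mu=h$ if $s=0$, and $\mu=\omega$ if $s=1$.

**Lemma 4.1.** *We have $r_1(\varphi)=O(E)$ and $r_2(\eta)=O(E)$. Every solution of (4.2) satisfies*

$$
\tau^{-1}(n\cdot Z,\varphi)-c(K,\varphi)=r_1(\varphi)+O(\|Z\|_0+\lambda\|Z\|_1+\mu\|K\|_0),\tag{4.3}
$$

$$
(K,n\cdot\eta)+a(Z,\eta)+\beta(Z,\eta)+a(\theta,n\cdot\eta)=r_2(\eta)+O(\omega\|Z\|_0+\mu\|K\|_0).\tag{4.4}
$$

*If $s=0$, then also $\tau^{-1}(n\cdot Z,\varphi)-m_Y^h(K,\varphi)=r_1(\varphi)+O(\lambda\|Z\|_1)$.*

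*Proof.* The first fundamental form of $Y$ is $(\Pi+\rho W)^2+\nabla\rho\otimes\nabla\rho$. So the coefficients of $m_Y$ and $a_Y$ differ from those of $(\cdot,\cdot)$ and $a$ by at most $C(|\rho|+|\nabla\rho|^2)$. By (4.1), this quantity is $\lesssim E$ in $L^p$ and $\lesssim h^{1-2\kappa}(h+\tau)$ in $L^\infty$. Moreover, (3.8) gives

$$
\Big|\int_\Sigma f\cdot(\nu_h(0)-\nu)\Big|\lesssim\big(\|\rho\|_0+\tau\|Iv-v\|_0\big)\|f\|_1'\lesssim E\|f\|_1' .\tag{4.5}
$$

*The residuals.* We make four replacements, each at cost $O(E)$:

- the quadrature by exact integration, using (3.6);
- the forms of $Y$ by those of $\Sigma$;
- $\nu_h(0)$ by $\nu$, using (4.5);
- $RH$ and $Iv$ by $H$ and $v$, using $a(RH-H,\varphi)=0$ and $\tau\|Iv-v\|_1\lesssim\gamma$.

Then (3.2) gives $r_1=O(E)$ and $r_2(\eta)=a(\theta,n\cdot\eta)-a(\rho n,\eta)+O(E)$. By (3.1), $a(\rho n,\eta)=a(\rho,n\cdot\eta)+O(E)$. By (3.4),

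$$
a(w,n\cdot\eta)=a\big(w,(1-I)(n\cdot\eta)\big)=O(h^{\ell+1}).
$$

Hence $r_2=O(E)$.

*The first equation.* In $\int^h_\Sigma\varphi Z\cdot\nu_h(\bar Z)$, we successively remove $\bar Z$, remove the quadrature, replace $\nu_h(0)$ by $\nu$, and replace $\nu$ by $n$. By (3.6), (3.8), (3.9) and (4.5), the total cost is

$$
O\big((\|\bar Z\|_0+h^2+E)\|Z\|_1+\vartheta\tau\|Z\|_0\big)=\tau\,O(\lambda\|Z\|_1+\vartheta\|Z\|_0).
$$

The term with $\mathcal D_{\bar Z}$ is $O(\vartheta\|Z\|_0)$ by (3.8). Finally, $c_Y^h(K,\varphi)-c(K,\varphi)=O(\mu\|K\|_0)$ by (3.6), the $L^\infty$ bound on the coefficients, and an inverse estimate. This proves (4.3) and the last assertion.

*The second equation.* In the same way, $a_Y^h(Z,\eta)-a(Z,\eta)=O(\omega\|Z\|_0)$.

Next, $|\nu_h(0)-n|\lesssim|\rho|+|\nabla\rho|+\vartheta\tau$ and $|\nu_h(\bar Z)-\nu_h(0)|\lesssim\vartheta\omega$. By (3.6), (3.9) and $\|\rho\|_1\lesssim h$, the first term of the second equation in (4.2) equals $(K,n\cdot\eta)+O(\mu\|K\|_0)$.

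In the term with $\mathcal D_{\bar Z}$, we remove $\bar Z$, remove the quadrature, replace $Y+\frac23\tau Iv$ by $P$, and replace $RH$ by $H_\Sigma$. By (3.6), (3.8) and (3.9), each step costs $O(\omega\|Z\|_0)$. What remains is $\beta(Z,\eta)$, since $\mathcal J'(P)Z=(n\operatorname{div}Z-(\nabla Z)^\top n)|\mathcal J(P)|$. ∎

### 4.2. Well-posedness and stability of one step

We split $Z$ into its nodal normal and tangential parts:

$$
\sigma=I(n\cdot Z),\qquad\xi=Z-I(\sigma n).
$$

Put $u=\theta+\sigma$.

**Lemma 4.2.** *The step (2.1) has a solution, unique if $\vartheta=0$, such that*

$$
\|\sigma\|_0\lesssim E,\qquad\|Z\|_0\lesssim E+(1-s)g,\qquad\|Z\|_1\lesssim\Theta.\tag{4.6}
$$

*Moreover, in the sense of distributions on $\Sigma$,*

$$
\tau^{-1}\sigma+Au=F+G,\qquad\|F\|_{1-k}\lesssim E,\qquad\|G\|_{-1}\lesssim g.\tag{4.7}
$$

*Proof.* Let $(Z,K)$ solve (4.2), and set

$$
D=E+\|\sigma\|_0+\mu\|K\|_0,\qquad B=\lambda\|\sigma\|_1+(1-s)h\tau^{-1}\|\sigma\|_0 .
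$$

An inverse estimate and the definitions of $\lambda$ and $\delta$ give

$$
\tau^{1/2}B\lesssim h^{-2\kappa}\delta\|\sigma\|_0,\qquad B\lesssim\delta\big(\|\sigma\|_1+\tau^{-1/k}\|\sigma\|_0\big).\tag{4.8}
$$

*Step 1: the tangential part.* Let $\eta\in\mathbb V^d$ be tangential at the nodes. Then $n\cdot\eta=(1-I)(n\cdot\eta)$, so (3.4) gives

$$
(K,n\cdot\eta)=O(h^2\|K\|_0),\qquad a(\theta,n\cdot\eta)=O(h\|\theta\|_1)=O(\|\theta\|_0).
$$

Likewise, (3.1) and (3.4) give $(a+\beta)(I(\sigma n),\eta)=O(\|\sigma\|_0)$. Thus (4.4) yields

$$
a(\xi,\eta)+\beta(\xi,\eta)=O(D+\omega\|\xi\|_0).\tag{4.9}
$$

Take $\eta=\xi$. Since $\|\xi-\Pi\xi\|_{1,2}\lesssim h\|\xi\|_{1,2}$, Lemma 3.1 applies. With $H^1\subset L^p$, we obtain $\|\xi\|_0\lesssim\|\xi\|_{1,2}\lesssim D$.

For $\chi\in\mathbb V$, (3.1) and (3.4) give

$$
a(\xi,I(\chi n))=a(n\cdot\xi,\chi)+O(\|\xi\|_0)=O(\|\xi\|_0).
$$

Every $\eta\in\mathbb V^d$ splits stably into such a field $I(\chi n)$ and a nodally tangential field. Together with (4.9), this gives $a(\xi,\eta)=O(D)$ for all $\eta\in\mathbb V^d$. By (3.5),

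$$
\|\xi\|_1\lesssim D.\tag{4.10}
$$

*Step 2: the normal part.* Test (4.4) with $\eta=I(\chi n)$, and use $\|n\cdot Z-\sigma\|_0\lesssim h^2\|Z\|_1$ in (4.3). By (3.1), (3.4) and (4.10),

$$
(K,\chi)+a(u,\chi)=O(D),\qquad\tau^{-1}(\sigma,\varphi)-c(K,\varphi)=O(D+\lambda\|\sigma\|_1).
$$

For smooth $y$ and $z$, take $\chi=Ry$ and $\varphi=Rz$. Since $u,K\in\mathbb V$, we have $a(u,Ry)=a(u,y)$ and $a(K,Rz)=a(K,z)$. We use $\|z-Rz\|_0'\lesssim h^{1+s}\|z\|'_{1+s}$ and $\|y-Ry\|_0'\lesssim h\|y\|'_1$. This gives

$$
\begin{aligned}
|(K,y)+a(u,y)|&\lesssim D\|y\|_1',\\
|\tau^{-1}(\sigma,z)-(K,(-\Delta)^sz)|&\lesssim B\|z\|_1'+D\|z\|'_{1+s}.
\end{aligned}\tag{4.11}
$$

Choosing $y=(-\Delta)^sz$ eliminates $K$. Hence $\tau^{-1}\sigma+Au=F+G$ with $\|F\|_{1-k}\lesssim D$ and $\|G\|_{-1}\lesssim B$. Equivalently,

$$
\sigma=\tau(1+\tau A)^{-1}(F+G-A\theta).\tag{4.12}
$$

*Step 3: the curvature.* We claim that

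$$
D\lesssim E+\|\sigma\|_0+(1-s)B.\tag{4.13}
$$

Let $s=0$. The last assertion of Lemma 4.1, (3.7) and an inverse estimate give

$$
h\|K\|_0\lesssim h\tau^{-1}\|\sigma\|_0+E+\lambda\|Z\|_1\lesssim B+E+\lambda D .
$$

Since $\lambda\to0$, the claim follows.

Let $s=1$. Every smooth function is a constant plus $-\Delta z$ for some $z$. So (4.11), with $y=1$ in its first line, gives $\|K\|_0\lesssim\tau^{-1}\|\sigma\|_{-2}+D+B$. By (3.3) and (4.12), $\|\sigma\|_{-2}\lesssim\tau^{1/2}D+\tau B$. Since $\mu=h^{-3\kappa}\delta\tau^{1/2}$, (4.8) yields

$$
\mu\|K\|_0\lesssim h^{-3\kappa}\delta\,(D+\tau^{1/2}B)\lesssim h^{2\kappa}D .
$$

This proves (4.13).

*Step 4: conclusion.* Apply (3.3) to (4.12) with $\|A\theta\|_{-k}\lesssim\|\theta\|_0$. We obtain

$$
\|\sigma\|_0\lesssim E+\tau^{1/k}D+\tau^{1-1/k}B\lesssim E+\tau^{1/k}\|\sigma\|_0+\tau^{1/2}B .
$$

By (4.8), the last two terms can be absorbed. So $\|\sigma\|_0\lesssim E$.

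Up to this point, $E$ has served only as a bound for the data $r_1$, $r_2$ and $\|\theta\|_0$. For the homogeneous version of (4.2), the same argument gives $\sigma=0$, then $D=0$, and so $Z=0$ and $K=0$. Hence (4.2) is uniquely solvable.

Now use $\|A\theta\|_{1-k}\lesssim\|\theta\|_1$ in (4.12). This gives

$$
\|\sigma\|_1+\tau^{-1/k}\|\sigma\|_0\lesssim\|\theta\|_1+D+B\lesssim\Theta+B .
$$

By (4.8), the left side is $\lesssim\Theta$, and $B\lesssim\delta\Theta\lesssim g$. With (4.10) and (4.13), we obtain (4.6) and (4.7). For $s=0$, the part of $F$ bounded by $B$ is moved into $G$.

This settles the case $\vartheta=0$. If $\vartheta=1$, then $s=1$ and $\|Z\|_0\lesssim h^{-\kappa}\gamma$. So the continuous map $\bar Z\mapsto Z$ sends the ball $\|\bar Z\|_0\le h^{-2\kappa}\gamma$ into itself. Brouwer's theorem gives a fixed point. ∎

### 4.3. The new surface

We first verify (H1) for $m+1$. Extend $v$ constantly along the normals of $\Sigma^m$, and let $e^m=Y^m-X^m$. Then

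$$
e^{m+1}=e^m+\tau\big(v(Y^m)-v(X^m)\big)+\tau(I-1)v(Y^m)+Z .
$$

By (4.6), $[\![Z]\!]_j\lesssim h^{1-\ell-\kappa}\Theta_m$ for every $j$. Therefore

$$
[\![e^{m+1}]\!]_\ell\le(1+C\tau)[\![e^m]\!]_\ell+C\tau h+Ch^{1-\ell-\kappa}\Theta_m .
$$

By (H2) and $\Theta_0\lesssim h^\ell$, the last terms sum to at most $C(h^{1-\kappa}+h^{1-\ell-2\kappa}\gamma/\tau)$. Gronwall's lemma gives

$$
[\![Y^{m+1}-X^{m+1}]\!]_\ell\lesssim\lambda\lesssim h^{8\kappa}.\tag{4.14}
$$

So (H1) holds for $m+1$, and $P^{m+1}$, $\rho^{m+1}$, $\theta^{m+1}$, $w^{m+1}$ are defined.

We compare consecutive time levels as functions on $\widehat\Gamma_h$. Put $u^{m+1}=\theta^m+\sigma$ and $\psi^m=(X^m)^{-1}\circ P^m$. For $f$ on $\widehat\Gamma_h$ and $z$ on $\Gamma(0)$, let

$$
\langle f,z\rangle_m=\int_{\widehat\Gamma_h}f\,(z\circ\psi^m)\,|\mathcal J(P^m)| .
$$

**Lemma 4.3.** *We have $\|\theta^{m+1}-u^{m+1}\|_0\lesssim\gamma$ and $\|\theta^{m+1}-u^{m+1}\|_1\lesssim g_m$. Moreover,*

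$$
|\langle\theta^{m+1},z\rangle_{m+1}-\langle u^{m+1},z\rangle_m|\lesssim\tau(E_m+g_m)\|z\|_1'+\tau h^\kappa\gamma\,t_{m+1}^{-1}\|z\|_0'.\tag{4.15}
$$

*Proof.* Let $\tau_m=\tau+h^{1-\ell-\kappa}\Theta$. By (4.1),

$$
\tau_mE\lesssim\tau(E+\lambda\Theta)\lesssim\tau(E+g),\qquad\tau_mh^\ell\lesssim g.\tag{4.16}
$$

We have $[\![Y^{m+1}-Y^m]\!]_j\lesssim\tau_m$ for every $j$. The same bound therefore holds for the increments of $P$, $\rho$ and $\psi$.

The maps $\pi_0((1-r)\psi^m+r\psi^{m+1})$, $0\le r\le1$, are piecewise smooth and uniformly bi-Lipschitz. Differentiating in $r$ gives

$$
\|z\circ\psi^{m+1}-z\circ\psi^m\|_j'\lesssim\tau_m\|z\|'_{j+1},\qquad j=0,2,\tag{4.17}
$$

where the norm on the left is taken elementwise.

*The height.* We have $Y^{m+1}=(\mathrm{id}+\tau v)(P)+b$, where $b=\rho n+Z+\tau(Iv-v)$. The first summand lies on $\Sigma^{m+1}$, and the normal $n^+$ at that point is $n+O(\tau)$ in $C^1$. By (4.1) and (4.6),

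$$
\|b\|_0\lesssim E+g\lesssim h^{-\kappa}g,\qquad\|b\|_{0,\infty}\lesssim h^{-2\kappa}g,\qquad\|b\|_1\lesssim h^\ell .
$$

Taylor expansion of the signed distance function gives

$$
q:=\rho^{m+1}-\rho-\sigma=(n^+-n)\cdot b+(1-I)(n\cdot Z)+\tau n\cdot(Iv-v)+Q[b,b].
$$

Here $Q$ is a quadratic form depending smoothly on $(P,b)$. Since $h^2\Theta\lesssim\tau g$ and $h^{-3\kappa}\gamma\lesssim h^\kappa\tau$, we find

$$
\|q\|_0\lesssim\tau(E+g)+\tau h^\kappa\gamma\,t_{m+1}^{-1}\lesssim\gamma,\qquad\|q\|_1\lesssim\tau h^\ell+h\Theta+h^{\ell-2\kappa}g\lesssim g.\tag{4.18}
$$

*The Ritz error.* Let $a^m$ be the form $a$ of $\Sigma^m$, pulled back by $P^m$. The coefficients of $a^{m+1}-a^m$ are bounded by $C\tau_m$. We have

$$
w^{m+1}-w^m-(1-I)(\rho^{m+1}-\rho^m)\in\mathbb V,
$$

and $a^{m+1}(w^{m+1}-w^m,\chi)=(a^m-a^{m+1})(w^m,\chi)$ for all $\chi\in\mathbb V$. So (3.5) gives

$$
\|\nabla(w^{m+1}-w^m)\|_0\lesssim\tau_mh^\ell.\tag{4.19}
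$$

Since $\theta^{m+1}-u^{m+1}=q-(w^{m+1}-w^m)$, the first two assertions follow from (4.16), (4.18) and (4.19).

Given $z$, let $\zeta^m$ be the mean-free solution of $-\Delta\zeta^m=z-\bar z$ on $\Sigma^m$, where $\bar z$ is the mean of $z$ there. Functions are transported between $\Sigma^m$ and $\Gamma(0)$ by $X^m$. Elliptic regularity gives

$$
\|\zeta^m\|_3'\lesssim\|z\|_1',\qquad\|\zeta^{m+1}-\zeta^m\|_3'\lesssim\tau\|z\|_1'.
$$

Since $w^m$ is mean-free and $a^m$-orthogonal to $\mathbb V$,

$$
\langle w^m,z\rangle_m=a^m\big(w^m,(1-I)(\zeta^m\circ\psi^m)\big).
$$

We take the increment of each of the three factors, using (4.19) for the second and (4.17) with $j=2$ for the third. The result is

$$
|\langle w^{m+1},z\rangle_{m+1}-\langle w^m,z\rangle_m|\lesssim\tau_mh^{\ell+1}\|z\|_1'.\tag{4.20}
$$

The difference in (4.15) equals

$$
\langle q,z\rangle_{m+1}+\big(\langle\rho+\sigma,z\rangle_{m+1}-\langle\rho+\sigma,z\rangle_m\big)-\big(\langle w^{m+1},z\rangle_{m+1}-\langle w^m,z\rangle_m\big).
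$$

By (4.17), the middle term is bounded by $C\tau_mE\|z\|_1'$. Now (4.16), (4.18) and (4.20) give (4.15). ∎

### 4.4. Proof of Theorem 2.1

It remains to verify (H2) for $M=m+1$. On $\Gamma(0)$, define

$$
U^{-1}=0,\qquad U^0=\theta^0\circ(\psi^0)^{-1},\qquad U^{i+1}=u^{i+1}\circ(\psi^i)^{-1}.
$$

Let $A^i$ be the operator $A$ of $\Sigma^i$, pulled back by $X^i$. Its coefficients, and the area density of $X^i$, change by $O(\tau)$ per step in every $C^j$ norm.

By Lemma 4.3, $E_i\lesssim\gamma+\|U^i\|_0$. Combine (4.7) at level $i$ with (4.15) at level $i-1$, the latter being unnecessary for $i=0$. For $0\le i<M$ we obtain

$$
U^{i+1}-U^i+\tau A^iU^{i+1}=\tau(F^i+G^i+J^i),
$$

where

$$
\|F^i\|_{1-k}\lesssim\gamma+\|U^i\|_0+\|U^{i-1}\|_0,\qquad\|G^i\|_{-1}\lesssim\gamma\,t_{i+1}^{-1/2},\qquad\|J^i\|_0\lesssim h^\kappa\gamma\,t_{i+1}^{-1}.
$$

Freeze the operator at $\bar A=A^{M-1}$. Duhamel's formula reads

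$$
U^M=(1+\tau\bar A)^{-M}U^0+\tau\sum_{i<M}(1+\tau\bar A)^{-(M-i)}\big(F^i+G^i+J^i+(\bar A-A^i)U^{i+1}\big).
$$

For $j=0,1$, we have $\|(\bar A-A^i)U\|_{j-k}\lesssim(t_M-t_{i+1})\|U\|_j$. By (3.3), the last term in the sum contributes at most $C\tau\sum_{1\le i<M}\|U^i\|_j$ to $\|U^M\|_j$.

Put $d_i=t_M-t_i$. Since $\|U^0\|_0\lesssim\gamma$, (3.3) gives

$$
\|U^M\|_0\lesssim\gamma+\tau\sum_{i<M}\Big(d_i^{-1+1/k}\big(\gamma+\|U^i\|_0+\|U^{i-1}\|_0\big)+\gamma\,d_i^{-1/k}t_{i+1}^{-1/2}+h^\kappa\gamma\,t_{i+1}^{-1}\Big).
$$

The last two terms sum to at most $C\gamma$. The same inequality holds for all smaller indices. So the discrete Gronwall lemma with a weakly singular kernel gives $\|U^i\|_0\lesssim\gamma$ for $i\le M$.

With this bound, (3.3) also gives

$$
\begin{aligned}
\|U^M\|_1&\lesssim\gamma\,t_M^{-1/k}+\gamma\tau\sum_{i<M}\Big(d_i^{-1}+d_i^{-2/k}t_{i+1}^{-1/2}+d_i^{-1/k}t_{i+1}^{-1}\Big)+\tau\sum_{1\le i<M}\|U^i\|_1\\
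&\lesssim\gamma\,|\log h|\,t_M^{-1/2}+\tau\sum_{1\le i<M}\|U^i\|_1 .
\end{aligned}
$$

Gronwall's lemma and Lemma 4.3 now yield

$$
\|\theta^M\|_0\lesssim\gamma,\qquad\|\theta^M\|_1\lesssim\gamma\,|\log h|\,t_M^{-1/2}.
$$

The constants do not depend on $M$. So (H2) holds for small $h$, and the induction is complete.

Part 1 of the theorem follows from (4.14). Part 3 follows from $\|\rho^m\|_0\lesssim\gamma$. Finally, $\Gamma_h^m$ is a normal graph over $\Sigma^m$ of height $\|\rho^m\|_{0,\infty}\lesssim h^{-\kappa}\gamma\lesssim\tau$, which gives Part 2. ∎

## 5. Smaller time steps for elements of higher degree

This section proves Theorem 2.2. As in [19], we use an energy argument for the error in the parametrization.

Now $\|\cdot\|_j$ denotes the $H^j(\Sigma)$ norm on $\Sigma=\Sigma^m$, and $O(\cdot)$ has its usual meaning. We apply Section 3.2 with $P=X^m$, and choose $N$ so that $\tau^{N-1}\le h^\ell$. Write $Y^m=\mathrm{id}+e$ and $\rho=n\cdot e$. The induction hypothesis is

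$$
\|e\|_{1,\infty}\le\tau.\tag{5.1}
$$

It holds for $m=0$. Under (5.1), the elements are nondegenerate. The vectors $\int\varphi\,\mathcal J(Y^m)$ span $\mathbb R^d$, as one sees by taking for $\varphi$ the components of $In$. These two conditions imply unique solvability of the next step, by the well-posedness theorems of [14].

Let $\tilde c=c+s(\cdot,\cdot)$ be the inner product of $H^s$, and set $|f|_-=\sup_{\chi\in\mathbb V}(f,\chi)/\tilde c(\chi,\chi)^{1/2}$. Then

$$
\|f\|_0^2\lesssim|f|_-\|f\|_1+h^2\|f\|_1^2,\qquad\|\eta\|_1\lesssim\|\nabla\eta\|_0+|n\cdot\eta|_- .\tag{5.2}
$$

For the first bound, write $f=Rf+(f-Rf)$. For the second, use Poincaré's inequality and test with the components of $In$.

### 5.1. Error equations

Put $Y=Y^m$, $v^Y=v+(\nabla v)e$ and $H^Y=H+e\cdot\nabla H$. Define

$$
Z=Y^{m+1}-Y-\tau v^Y,\qquad K=H_h^{m+1}-H^Y .
$$

The residuals of $(v^Y,H^Y)$ are

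$$
\int_{\widehat\Gamma_h}\varphi\,v^Y\cdot\mathcal J(Y)-c_Y(H^Y,\varphi)\qquad\text{and}\qquad\int_{\widehat\Gamma_h}H^Y\eta\cdot\mathcal J(Y)+a_Y(Y+\tau v^Y,\eta).
$$

We expand them in $e$. The terms of order zero are $O(\tau^N)$ by (3.2). By (5.1), the quadratic remainders are bounded by $C\tau\|e\|_1\|\varphi\|_s$ and $C\tau\|e\|_1\|\eta\|_1$. The linear terms may be computed for smooth $e$, as follows.

- A tangential $e$ is an infinitesimal reparametrization of $(\mathrm{id},v,H)$. It only moves the test function in (3.2). After integration by parts, its contribution is $O(\tau^N\|e\|_1)$ times the $L^2$ norm of the test function.
- For $e=\rho n$, the first residual changes by $O(\|\rho\|_1\|\varphi\|_s)$. For the second, we use that the mean curvature varies by $\Delta\rho+|W|^2\rho$. The change is therefore $a(\rho,n\cdot\eta)-(|W|^2\rho,n\cdot\eta)+O(\tau\|\rho\|_1\|\eta\|_1)$.

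Introduce

$$
\mathcal E^m=\tau^{-1}|\rho|_-^2+\|\nabla e\|_0^2,\qquad\Omega=(\tau\mathcal E^m)^{1/2}+h^\ell,\qquad\Lambda=\|\rho\|_1+\|Z\|_1+\tau^{-1/2}|n\cdot Z|_- .
$$

By (5.2), $|\rho|_-+\tau^{1/2}\|e\|_1\lesssim\Omega$ and $\|\rho\|_0\lesssim(\Omega\Lambda)^{1/2}+h\Lambda$. By (5.1), the coefficients of the forms of $Y$ and $\Sigma$ differ by $O(\tau)$. Hence (2.1) implies

$$
|\tau^{-1}(n\cdot Z,\varphi)-c(K,\varphi)|\lesssim(\Lambda+\Omega+\tau\|K\|_s)\|\varphi\|_s,\tag{5.3}
$$

$$
|(K,n\cdot\eta)+a(Z,\eta)+a(\rho,n\cdot\eta)|\lesssim\|\rho\|_0\|n\cdot\eta\|_0+\big(\tau^{1/2}(\Lambda+\Omega)+\tau\|K\|_0\big)\|\eta\|_1.\tag{5.4}
$$

Write $K=K_h+K'$, where $K_h$ is the $\tilde c$-orthogonal projection of $K$ onto $\mathbb V$. Then $-K'$ is the projection error of $H^Y$. Since $e$ differs from an element of $\mathbb V^d$ by the interpolation error of $X^m$, (3.4) gives

$$
\|K'\|_s\lesssim h^{1-s}(h^\ell+h\|e\|_1).
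$$

By duality and $\ell\ge2$, we have $\|K'\|_{-1}\lesssim h^{1+s}\|K'\|_s$. As $h^6\le\tau$, it follows that

$$
\|K'\|_{-1}+\tau^{1/2}\|K'\|_s\lesssim\Omega.\tag{5.5}
$$

Testing (5.4) with $\eta=I(\chi n)$ gives

$$
|(K_h,\chi)|\lesssim\big(\Lambda+\Omega+(h^2+\tau)\|K_h\|_0\big)\|\chi\|_1 .
$$

The choice $\chi=K_h$, together with $\tau\le h^{3/2}$, yields $h\|K_h\|_0\lesssim\Lambda+\Omega$. The choice $\chi=Rf$ for $f\in H^1$ then bounds $\|K_h\|_{-1}$. Finally, we test (5.3) with $\varphi=K_h$. Altogether,

$$
\|K_h\|_{-1}+\tau^{1/2}\|K_h\|_s\lesssim\Lambda+\Omega.\tag{5.6}
$$

### 5.2. Proof of Theorem 2.2

Let $\tilde e=e+Z$, so that $e^{m+1}=\tilde e+\tau(\nabla v)e$. We test (5.4) with $\eta=Y^{m+1}-IX^{m+1}$, which satisfies $\|\eta-\tilde e\|_1\lesssim\Omega$. We test (5.3) with the function $\varphi\in\mathbb V$ defined by

$$
\tilde c(\varphi,\chi)=(n\cdot\tilde e,\chi)\qquad\text{for all }\chi\in\mathbb V .
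$$

Then $\|\varphi\|_s+\tau^{1/2}\|\eta\|_1\lesssim\Omega+\tau^{1/2}\Lambda$ and $\|n\cdot\eta\|_1\lesssim\Lambda+\Omega$.

When the two equations are added, $\tilde c(K_h,\varphi)$ cancels $(K_h,n\cdot\tilde e)$. The other terms containing $K$ are controlled by (5.5) and (5.6). With $\tilde{\mathcal E}=\tau^{-1}|n\cdot\tilde e|_-^2+\|\nabla\tilde e\|_0^2$, we obtain

$$
\begin{aligned}
&\tfrac12(\tilde{\mathcal E}-\mathcal E^m)+\tfrac1{2\tau}|n\cdot Z|_-^2+\tfrac12\|\nabla Z\|_0^2+\|\nabla\rho\|_0^2+a(\rho,n\cdot Z)\\
&\qquad\lesssim(\Lambda+\Omega)\big(\Omega+\tau^{1/2}\Lambda+\|\rho\|_0\big).
\end{aligned}
$$

By (3.1), $|a(\rho,n\cdot Z)|\le\|\nabla\rho\|_0\|\nabla Z\|_0+C\|\rho\|_0\Lambda$. The quadratic form $x^2-xy+\frac12y^2$ is positive definite. So (5.2) and Young's inequality give a constant $c_0>0$ with

$$
\tilde{\mathcal E}+c_0\Lambda^2\le\mathcal E^m+C\Omega^2.\tag{5.7}
$$

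We now pass to $\Sigma^{m+1}$. Its normal is $n-\tau(\nabla v)^\top n+O(\tau^2)$. In $\rho^{m+1}$, the two terms $\pm\tau n\cdot(\nabla v)e$ therefore cancel, and

$$
\|\rho^{m+1}-n\cdot\tilde e\|_0\lesssim\tau\|Z\|_0+\tau^2\|e\|_0\lesssim\tau(\Lambda+\Omega).
$$

The metric changes by $O(\tau)$, and $\|n\cdot\tilde e\|_0\lesssim\Lambda$. Hence the norm $|\cdot|_-$ of $\rho^{m+1}$ on $\Sigma^{m+1}$ is at most $(1+C\tau)|n\cdot\tilde e|_-+C\tau(\Lambda+\Omega)$. It follows that

$$
\mathcal E^{m+1}\le(1+C\tau)\tilde{\mathcal E}+C(\Lambda+\Omega)(\Omega+\tau^{1/2}\Lambda).
$$

Combining this with (5.7) gives

$$
\mathcal E^{m+1}\le(1+C\tau)\mathcal E^m+Ch^{2\ell}.
$$

Since $\mathcal E^0\lesssim h^{2\ell}/\tau$, Gronwall's lemma yields $\|e^{m+1}\|_1\lesssim h^\ell\tau^{-1/2}$. By an inverse estimate,

$$
\|e^{m+1}\|_{1,\infty}\lesssim h^{\ell-1}\tau^{-1/2}\le h^{\ell-1-3\alpha/2}\,\tau .
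$$

The exponent of $h$ is positive, so (5.1) holds for $m+1$ when $h$ is small. The theorem follows from (5.1) and $X^m=X(t_m)+O(\tau)$. ∎

## 6. Conclusions

The isoparametric schemes of [14] converge for every degree, for both flows, and with the quadrature rules of $(\mathcal A2)$. This includes the original BGN method for surfaces and the Bao–Zhao method. For smooth solutions and the stated time steps, solvability and mesh regularity no longer have to be assumed.

The results fall short of the estimate $O(\tau+h^{\ell+1})$ for $\tau\simeq h^{\ell+1}$ that the experiments in [14] suggest. For $\ell=1$ we miss this range by an arbitrarily small power of $h$, so Theorem 2.1 does not contain the endpoint result for curves in [18]. For $\ell\ge2$, the order $\ell+1$ is proved only relative to the surfaces $\Sigma^m$. We do not know whether convergence on surfaces holds without any lower bound on $\tau$; mesh deterioration for very small time steps is reported in [13]. We also do not prove uniqueness for the nonlinear scheme.

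## Appendix A. Construction of the comparison surfaces

We prove Lemma 3.2. Let $U(t)$ be a smooth family of embeddings of $\Gamma(0)$, extended smoothly beyond $T$. On its image at time $t$, define

$$
v=\frac{U(t+\tau)-U(t)}\tau,\qquad\nu=\frac{\mathcal J^\vartheta(U(t),U(t+\tau))}{|\mathcal J(U(t))|}=n+\tau\nu_1,\qquad H=\frac{n\cdot\Delta(\mathrm{id}+\tau v)}{n\cdot\nu},
$$

and

$$
\mathcal F_1=v\cdot\nu-(-\Delta)^sH,\qquad\mathcal F_2=\Pi(H\nu_1-\Delta v).
$$

These quantities are smooth in $\tau$ up to $\tau=0$, and $H\nu-\Delta(\mathrm{id}+\tau v)=\tau\mathcal F_2$. So it suffices to achieve $\mathcal F=(\mathcal F_1,\mathcal F_2)=O(\tau^N)$.

At $\tau=0$ we have $v=\partial_tU$, and the limit $\mathcal F^0$ is given by

$$
\mathcal F_1^0=v\cdot n-(-\Delta)^sH_\Sigma,\qquad(\mathcal F_2^0,\eta)=a(v,\eta)+\beta(v,\eta)\quad\text{for tangential }\eta .
$$

Let $L$ be the operator on tangential fields associated with $a+\beta$. It is elliptic, and it is invertible by Lemma 3.1. Hence there is a unique smooth tangential field $\xi$ on $\Gamma(t)$ such that $v=\mathcal Vn+\xi$ makes $\mathcal F^0_2$ vanish. Let $X$ be the flow of this velocity field. Then $\mathcal F^0(X)=0$.

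Suppose that $U=X+\tau X_1+\dots+\tau^{j-1}X_{j-1}$ gives $\mathcal F=\tau^jf+O(\tau^{j+1})$ on $[0,T]$. The component $f_2$ is tangential to $\Gamma(t)$. Adding $\tau^jX_j$ removes the leading term provided that

$$
D\mathcal F^0(X)X_j=-f .
$$

Write $X_j=\rho n+(DX)\chi$, with $\chi(t)$ a vector field on $\Gamma(0)$.

A time-dependent reparametrization changes $\partial_tU$ only by a tangential field. Since $\mathcal F^0(X)=0$, the variation $(DX)\chi$ contributes nothing to $\mathcal F_1^0$, and it contributes $L((DX)\partial_t\chi)$ to $\mathcal F_2^0$. The variation $\rho n$ contributes to $\mathcal F^0_1$ the expression $\partial_t\rho+(-\Delta)^{1+s}\rho$ plus terms of lower order in space.

We first solve this linear parabolic equation for $\rho$, with $\rho(0)=0$. We then obtain $\partial_t\chi$ by inverting $L$, and integrate with $\chi(0)=0$. Both functions are smooth on $[0,T]$, and $X_j(0)=0$.

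After $N-1$ corrections, the maps $X^m=X(t_m)+\sum_{j=1}^{N-1}\tau^jX_j(t_m)$ have all the stated properties. ∎

## References

1. G. Bai, B. Kovács, B. Li. Maximal regularity of evolving FEMs for parabolic equations on an evolving surface. arXiv:2408.14096.
2. G. Bai, B. Li. A new approach to the analysis of parametric finite element approximations to mean curvature flow. *Found. Comput. Math.* 24 (2024), 1673–1737.
3. G. Bai, B. Li. Convergence of a stabilized parametric finite element method of the Barrett–Garcke–Nürnberg type for curve shortening flow. *Math. Comp.* 94 (2025).
4. W. Bao, Y. Li, D. Wang. Arbitrarily high-order structure-preserving parametric finite element methods for geometric PDEs via local pullback flow maps. arXiv:2610.04389.
5. W. Bao, Q. Zhao. A structure-preserving parametric finite element method for surface diffusion. *SIAM J. Numer. Anal.* 59 (2021), 2775–2799.
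6. J. W. Barrett, H. Garcke, R. Nürnberg. A parametric finite element method for fourth order geometric evolution equations. *J. Comput. Phys.* 222 (2007), 441–467.
7. J. W. Barrett, H. Garcke, R. Nürnberg. On the variational approximation of combined second and fourth order geometric evolution equations. *SIAM J. Sci. Comput.* 29 (2007), 1006–1041.
8. J. W. Barrett, H. Garcke, R. Nürnberg. On the parametric finite element approximation of evolving hypersurfaces in $\mathbb R^3$. *J. Comput. Phys.* 227 (2008), 4281–4307.
9. S. Demko, W. F. Moss, P. W. Smith. Decay rates for inverses of band matrices. *Math. Comp.* 43 (1984), 491–499.
10. A. Demlow. Higher-order finite element methods and pointwise error estimates for elliptic problems on surfaces. *SIAM J. Numer. Anal.* 47 (2009), 805–827.
11. G. Dziuk. An algorithm for evolutionary surfaces. *Numer. Math.* 58 (1990), 603–611.
12. K. Eriksson, C. Johnson. Adaptive finite element methods for parabolic problems I: A linear model problem. *SIAM J. Numer. Anal.* 28 (1991), 43–77.
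13. G. Gao, B. Li, R. Tang. Dual formulations of geometric curvature flows and their discretizations. arXiv:2604.18288.
14. H. Garcke, R. Nürnberg, S. Praetorius, G. Zhang. Isoparametric finite element methods for mean curvature flow and surface diffusion. arXiv:2503.10774.
15. J. Hu, B. Li. Evolving finite element methods with an artificial tangential velocity for mean curvature flow and Willmore flow. *Numer. Math.* 152 (2022), 127–181.
16. T. Huang, B. Li, R. Tang. A convergent finite element method with minimal deformation rate for mean curvature flow. arXiv:2602.14405.
17. B. Kovács, B. Li, C. Lubich. A convergent evolving finite element algorithm for mean curvature flow of closed surfaces. *Numer. Math.* 143 (2019), 797–853.
18. Y. Li. Convergence of the original BGN method for mean curvature flow. arXiv:2609.25402.
19. Y. Li. Convergence of isoparametric BGN methods for mean curvature flow of closed surfaces with high-order finite elements. arXiv:2610.08972.
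20. S. Ma, Q. Rao. High-order energy-stable BGN parametric finite element methods for geometric flows. arXiv:2608.29877.
21. Q. Rao. Tangential stability and fully discrete convergence of the classical BGN scheme for curve shortening flow. arXiv:2609.21868.
22. A. Seeger, C. D. Sogge. On the boundedness of functions of (pseudo-)differential operators on compact manifolds. *Duke Math. J.* 59 (1989), 709–736.
23. G. Zhang, B. D. Andrews, P. E. Farrell. Arbitrary-order structure-preserving discretizations for geometric curvature flows. arXiv:2605.20371.
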